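\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{exam}{Example}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title{Euclidean $k$-Center in High Dimensions:\\ Coresets, Streaming and Lower Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Euclidean $k$-center problem in unrestricted dimension. A subset of the input is an $\alpha$-coreset if it preserves the covering radius of every set of $k$ centers within a factor $\alpha$. Using two elementary facts about balls, we determine the worst-case size of such coresets for every $\alpha$. It is unbounded for $\alpha\le\sqrt2$ and equals $\Theta(k^{\rho(\alpha)})$ for $\alpha>\sqrt2$, where the integer $\rho(\alpha)$ is the escape time of an explicit scalar recursion. The upper bound is attained by a deterministic one-pass algorithm, which also handles outliers. The lower bound extends to arbitrary randomized summaries. As a consequence, the factor $2$ for streaming $k$-center can be beaten in space polynomial in $k$ and the dimension: $O(k^2)$ stored points give the ratio $1.97$, $O(k^3)$ points give $1.792$, and $(2k/\eps)^{O(1/\sqrt\eps)}$ points give $\sqrt2+\eps$. The best earlier ratio for general $k$, namely $1.8+\eps$, required space factorial in $k$.
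\end{abstract}

\section{Introduction}

The Euclidean $k$-center problem asks for $k$ congruent balls of least radius that cover a finite point set. For $k=1$ the answer is the Chebyshev center of the points. For general $k$, the farthest-point rule of Gonzalez \cite{Go} is a $2$-approximation, and a ratio below $1.822$ is NP-hard to achieve even in the plane \cite{FG}. For fixed $k$ there is an approximation scheme in every dimension \cite{BHI}, but it reads the data many times.

This paper asks how much of the data must be retained. Let $P$ be a finite sequence of points in $\R^d$, and let $z\ge0$ be the number of permitted outliers. The problem is
\[
({\rm KC})\qquad \min\{f(P,C):\ C\subset\R^d,\ 1\le |C|\le k\},
\]
where $f(P,C)$ is the least $R\ge0$ such that at most $z$ points of $P$ are farther than $R$ from $C$. The classical problem is the case $z=0$. A subsequence $S$ of $P$ is an \emph{$\alpha$-coreset} if
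\begin{equation}\label{core}
f(P,C)\le\alpha\, f(S,C)\qquad\text{whenever }1\le|C|\le k.
\end{equation}
The inequality $f(S,C)\le f(P,C)$ always holds. Let $N(k,z,\alpha)$ be the least number such that every $P$, in every dimension, has an $\alpha$-coreset with at most that many points.

Coresets in this strong sense have several uses.

\begin{exam}[Data streams]
If an $\alpha$-coreset can be maintained while the points arrive, then solving (KC) on it gives a one-pass $\alpha$-approximation.
\end{exam}

\begin{exam}[Distributed data]
For $z=0$, a union of $\alpha$-coresets is an $\alpha$-coreset of the union. One round of communication therefore gives the ratio $\alpha$, however the data are divided among the machines.
\end{exam}

\begin{exam}[Constrained centers]
Inequality (\ref{core}) holds for all $C$. The same coreset serves when the centers must come from a list of suppliers, or obey a budget, even if the constraint is announced after the data have been discarded.
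\end{exam}

In fixed dimension, $O(k/\eps^d)$ points give a $(1+\eps)$-coreset \cite{AP}, and $O(k/\eps^d+z)$ weighted points suffice with outliers \cite{BBM}. Without a bound on $d$, and for $z=0$, the first $k+1$ points chosen by the farthest-point rule form a $3$-coreset. For $k=1$, Agarwal and Sharathkumar \cite{AS} answer farthest-point queries within the factor $\sqrt2+\eps$ from ${\rm poly}(1/\eps)$ stored points, and their lower bounds rule out factors below $\sqrt2$. Halld\'orsson et al.\ \cite{HMV} reduced the number of points to $O(\eps^{-2}\log(1/\eps))$.

In the streaming model, Charikar et al.\ \cite{CCFM} obtained the ratio $8$ for (KC) with $O(k)$ stored points. McCutchen and Khuller \cite{MK} and Guha \cite{Gu} improved it to $2+\eps$ with $O((k/\eps)\log(1/\eps))$ points. These algorithms work in any metric space. Kim and Ahn \cite{KA} used Euclidean geometry to reach $1.8+\eps$, in space $O(2^k(k+3)!\,d/\eps)$. For $k=1$ the ratio $1.22$ is due to Chan and Pathak \cite{CP}, and the optimal ratio is the subject of the recent preprint \cite{MEB}. With outliers, ratios $1.73$ for $k=1$ \cite{ZM}, $1.8+\eps$ for $k=2$ \cite{HZ} and $4+\eps$ for general $k$ \cite{MK} have been obtained in space polynomial in $d$.

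This leaves two questions, and we know of no earlier answer to either. Can the ratio $2$ be beaten in one pass with space polynomial in both $k$ and $d$? How does $N(k,z,\alpha)$ grow with $k$ when $\sqrt2<\alpha<3$?

We answer both with two elementary facts about balls, which are special cases of an inequality for the Chebyshev center problem for an intersection of balls. Xia, Yang and Wang \cite{XYW} replace $x^Tx$ by a scalar, which makes all the ball constraints linear. The dual of the resulting linear program recovers Beck's quadratic program over the simplex \cite{Be}, and each point of the simplex yields a ball enclosing the intersection. The two facts correspond to two choices of that point, and we alternate between them. One finds close pairs inside a ball, and the other encloses the intersection of two balls in a smaller ball. Each round costs a factor $k$ in the size of the coreset.

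The number of rounds is given by the recursion
\begin{equation}\label{rec}
s_0=0,\qquad s_{j+1}=\frac{1+\alpha^2}{2}-\alpha\sqrt{1-s_j}\quad(\text{while }s_j\le1),
\qquad \rho(\alpha)=\min\{j:\ s_j>1\}.
\end{equation}
Losing one factor $k$ per round of a pigeonhole argument is a device known from the semi-ladder method of Fabia\'nski et al.\ \cite{FPST}. Bourneuf and Pilipczuk \cite{BP} obtained $k$-center coresets of size polynomial in $k$ for minor-closed graph classes along those lines. What is new here is the Euclidean recursion (\ref{rec}), the algorithm built on it, and the fact that it is tight.

The main results are as follows.
\begin{itemize}
\item The exponent $\rho(\alpha)$ is finite for $\alpha>\sqrt2$. It is a step function, and $\rho(\sqrt2+\eps)\sim 2^{3/4}\pi/\sqrt\eps$ as $\eps\downarrow0$. (Section 2)
\item For every $\alpha>\sqrt2$, a deterministic one-pass algorithm maintains an $\alpha$-coreset of $O_\alpha((z+1)k^{\rho(\alpha)})$ points. Hence (KC) has a one-pass $(\sqrt2+\eps)$-approximation in space polynomial in $k$, $z$ and $d$. (Section 3)
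\item This size is optimal: $N(k,z,\alpha)=\Theta_\alpha((z+1)k^{\rho(\alpha)})$ for every $\alpha>\sqrt2$. Any randomized summary that estimates $f(P,C)$ within the factor $\alpha$ needs $\Omega_\alpha(k^{\rho(\alpha)})$ bits. (Section 4)
\item Even estimating the optimal value of (KC) in one pass, within a factor below $1+1/\sqrt2$, needs $\Omega(k^2)$ bits. (Section 4)
\end{itemize}

We write $\|\cdot\|$ for the Euclidean norm, $B(a,r)$ for the closed ball with center $a$ and radius $r$, and $v({\rm KC})$ for the optimal value of (KC). Repeated points of a sequence are counted separately, and unions of subsequences are unions of their index sets. The letter $C$ always denotes a nonempty set of at most $k$ centers. ``Within distance $\delta$'' means at distance at most $\delta$. Constants in $O_\alpha$, $\Omega_\alpha$ and $\Theta_\alpha$ depend only on $\alpha$.

\section{Intersections of balls and the exponent}

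\subsection{Linear programming relaxation}

The following inequality is the weak duality half of the relaxation in \cite[Section 4.1]{XYW}.

\begin{lem}[\cite{Be,XYW}]\label{lem:lp}
Let $\lambda_1,\ldots,\lambda_n\ge0$ sum to one, and put $\bar a=\sum_i\lambda_ia_i$. Every $x\in\bigcap_{i=1}^nB(a_i,r_i)$ satisfies
\begin{equation}\label{sqp}
\|x-\bar a\|^2\le\sum_{i}\lambda_ir_i^2-\sum_{i<j}\lambda_i\lambda_j\|a_i-a_j\|^2 .
\end{equation}
\end{lem}
\begin{proof}
With $y=x^Tx$, the constraints read $y-2a_i^Tx\le r_i^2-\|a_i\|^2$. Take their combination with weights $\lambda_i$ and add $\|\bar a\|^2$ to both sides. The left side becomes $\|x-\bar a\|^2$. The right side is that of (\ref{sqp}), because $\sum_i\lambda_i\|a_i\|^2-\|\bar a\|^2=\sum_{i<j}\lambda_i\lambda_j\|a_i-a_j\|^2$.
\end{proof}

Uniform weights give a classical packing bound.

\begin{lem}[Rankin \cite{Ra}]\label{lem:pack}
Among any $\tau+1\ge2$ points in a ball of radius $r$, two are within distance $\sqrt{2(1+1/\tau)}\,r$.
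\end{lem}
\begin{proof}
Call the points $a_i$, and let $\delta$ be their least pairwise distance. The center of the ball lies in $\bigcap_iB(a_i,r)$. With $\lambda_i=1/(\tau+1)$, inequality (\ref{sqp}) gives $0\le r^2-\frac{\tau}{2(\tau+1)}\delta^2$.
\end{proof}

The second choice of weights concerns two balls.

\begin{lem}\label{lem:lens}
Let $0\le s\le1$, $h>0$ and $\|p-c\|>h+\sqrt{1-s}$. Then
$B(p,\sqrt{s+h^2})\cap B(c,1)$
is contained in a ball of radius $\sqrt s$. It is empty if $s=0$.
\end{lem}
\begin{proof}
Put $\sigma=\sqrt{1-s}$. Give $c$ the weight $h/(h+\sigma)$ and $p$ the weight $\sigma/(h+\sigma)$. The right side of (\ref{sqp}) is
\[
\frac{h(s+\sigma^2)+\sigma(s+h^2)}{h+\sigma}-\frac{h\sigma}{(h+\sigma)^2}\|p-c\|^2\le s+h\sigma-h\sigma=s .
\]
The case $s=0$ is the triangle inequality.
\end{proof}

\subsection{The exponent}

Write (\ref{rec}) as $s_{j+1}=\Phi_\alpha(s_j)$, where $\Phi_\alpha(s)=(1+\alpha^2)/2-\alpha\sqrt{1-s}$. For $0\le s\le1$ we have the identities
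\begin{align}
2\Phi_\alpha(s)-s&=\big(\alpha-\sqrt{1-s}\big)^2,\label{id1}\\
\Phi_\alpha(s)-s&=\Big(\sqrt{1-s}-\frac\alpha2\Big)^2+\frac{\alpha^2-2}{4}.\label{id2}
\end{align}
Identity (\ref{id1}) explains the recursion. By Lemma \ref{lem:pack}, a large set in a ball of squared radius $s_{j+1}$ has many pairs at squared distance at most about $2s_{j+1}$. By Lemma \ref{lem:lens} and (\ref{id1}), if $\|p-c\|>\alpha$ then $B(p,\sqrt{2s_{j+1}})\cap B(c,1)$ fits in a ball of squared radius $s_j$.

\begin{prop}\label{prop:rho}
Let $\alpha>\sqrt2$.
\begin{itemize}
\item[(a)] The number $\rho=\rho(\alpha)$ is finite, and $0=s_0<s_1<\cdots<s_{\rho-1}\le1<s_\rho$.
\item[(b)] There are numbers $\infty=\alpha_0>\alpha_1>\alpha_2>\cdots$ tending to $\sqrt2$ such that $\rho(\alpha)=j$ exactly when $\alpha_j<\alpha\le\alpha_{j-1}$. For $j\ge1$, $\alpha_j$ is the value of $\alpha$ at which $s_j=1$.
\item[(c)] As $\eps\downarrow0$, $\rho(\sqrt2+\eps)=(2^{3/4}\pi+o(1))/\sqrt\eps$.
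\end{itemize}
\end{prop}
\begin{proof}
(a) By (\ref{id2}), every step increases $s_j$ by at least $(\alpha^2-2)/4>0$.

(b) For $\alpha\ge\sqrt2$ and $s\in[0,1]$, $\Phi_\alpha(s)$ is continuous and strictly increasing in each argument. Since $\Phi_{\sqrt2}(1/2)=1/2$, all $s_j$ are at most $1/2$ when $\alpha=\sqrt2$. The function $s_1=(\alpha-1)^2/2$ increases through $1$ at $\alpha_1=1+\sqrt2$. Suppose that $s_j$ is continuous and increasing on $[\sqrt2,\alpha_j]$, with value $1$ at $\alpha_j$. Then $s_{j+1}$ is defined, continuous and strictly increasing there, with value $(1+\alpha_j^2)/2>1$ at $\alpha_j$. So it equals $1$ at a unique $\alpha_{j+1}\in(\sqrt2,\alpha_j)$. By (a), $\alpha_j\to\sqrt2$.

(c) Put $\gamma=\sqrt{\alpha^2-2}/(2\alpha)$ and $u_j=\sqrt{1-s_j}/\alpha-1/2$ for $0\le j<\rho$. All $u_j$ lie in $[-1/2,1/2]$, and (\ref{rec}) becomes
\[
u_j=u_{j+1}+u_{j+1}^2+\gamma^2\qquad(0\le j\le\rho-2).
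\]
With $\theta_j=\arctan(u_j/\gamma)$, the subtraction formula for the tangent gives
\begin{equation}\label{angle}
\theta_j-\theta_{j+1}=\arctan\frac{\gamma}{1+u_{j+1}}.
\end{equation}
We have $u_0=1/\alpha-1/2$, and $s_\rho>1$ gives $u_{\rho-1}<-1/(2\alpha^2)$. Hence the sum of (\ref{angle}) over $j$ tends to $\pi$ as $\alpha\downarrow\sqrt2$.

Fix $\xi\in(0,1/2)$. A step with $|u_{j+1}|>\xi$ lowers $u$ by more than $\xi^2$. So there are at most $\xi^{-2}$ such steps, and each contributes at most $2\gamma$ to the sum. Every other step contributes between $(1-o(1))\gamma/(1+\xi)$ and $\gamma/(1-\xi)$. As $\xi$ is arbitrary, $\gamma\rho\to\pi$. Finally, $\gamma\sim2^{-3/4}\sqrt\eps$ for $\alpha=\sqrt2+\eps$.
\end{proof}

Part (c) is a form of the known passage-time estimate for $x\mapsto x^2+c$ near $c=1/4$; see \cite{Kl}. The first breakpoints, rounded to three decimals, are
\[
\begin{array}{c|ccccc}
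j&1&2&3&4&5\\ \hline
\alpha_j&2.414&1.967&1.791&1.696&1.636
\end{array}
\]
In particular $\rho(1.97)=2$ and $\rho(1.792)=3$.

\section{Coresets in one pass}

Fix $\beta>\sqrt2$ and an integer $\tau\ge2$. In this section $\rho=\rho(\beta)$, and $s_0,\ldots,s_\rho$ is the sequence (\ref{rec}) with $\beta$ in place of $\alpha$.

\subsection{A filter for a known radius}

Put $n_0=0$, and for $j=1,\ldots,\rho$ define
\[
t_j=\min\{s_j,1\},\qquad D_j=\sqrt{2(1+1/\tau)\,t_j},\qquad M_j=kn_{j-1}+z+1,\qquad n_j=\tau M_j .
\]
Let $n^*=kn_\rho+z$. Since $n_\rho=(z+1)\tau\sum_{i=0}^{\rho-1}(k\tau)^i$ and $k\tau\ge2$,
\begin{equation}\label{size}
n^*+1\le3(z+1)(k\tau)^\rho .
\end{equation}
For $R>0$, the following rule selects a subsequence $T$ of its input.

\begin{center}
\fbox{\parbox{0.88\textwidth}{
{\bf Filter$(R)$}\\
Start with $T=\emptyset$. When a point $p$ arrives, append it to $T$ if, for every $j=1,\ldots,\rho$, fewer than $M_j$ points of $T$ lie in $B(p,D_jR)$. Otherwise reject $p$.}}
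\end{center}

For $\rho=1$ and $z=0$ this is the usual greedy net, and we claim no novelty for that case.

\begin{lem}\label{lem:sparse}
For $j=1,\ldots,\rho$, every ball of radius $\sqrt{t_j}\,R$ contains at most $n_j$ points of $T$. In particular, if $f(T,C)\le R$ for some $C$, then $|T|\le n^*$.
\end{lem}
\begin{proof}
Each point of $T$ has fewer than $M_j$ earlier points of $T$ within distance $D_jR$. So we can color $T$ greedily, in order of arrival, with $M_j$ colors in such a way that points of equal color are more than $D_jR$ apart. By Lemma \ref{lem:pack}, a ball of radius $\sqrt{t_j}\,R$ contains at most $\tau$ points of each color. The last assertion follows from $t_\rho=1$.
\end{proof}

\begin{lem}\label{lem:cover}
If $f(T,C)\le R$, then every rejected point $p$ satisfies $\dist(p,C)\le(\beta+3/\tau)R$.
\end{lem}
\begin{proof}
Scale so that $R=1$. For some $j$, the ball $B(p,D_j)$ contains at least $M_j=kn_{j-1}+z+1$ points of $T$. At most $z$ of them are farther than $1$ from $C$. Hence there is a $c\in C$ such that
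\begin{equation}\label{heavy}
B(p,D_j)\cap B(c,1)\ \text{ contains more than $n_{j-1}$ points of $T$.}
\end{equation}
Put $s=s_{j-1}\in[0,1]$. Since $D_j^2>t_j\ge s$, we may set $h=\sqrt{D_j^2-s}>0$.

Suppose that $\|p-c\|>h+\sqrt{1-s}$, and apply Lemma \ref{lem:lens}. If $j=1$, the set in (\ref{heavy}) is empty. If $j>1$, it lies in a ball of radius $\sqrt{s}=\sqrt{t_{j-1}}$, which contains at most $n_{j-1}$ points of $T$ by Lemma \ref{lem:sparse}. Both cases contradict (\ref{heavy}). Therefore $\|p-c\|\le h+\sqrt{1-s}$.

Let $b=\beta-\sqrt{1-s}$, so that $b>\sqrt2-1>1/3$. By (\ref{id1}),
\[
h^2=2t_j-s+\frac{2t_j}{\tau}\le 2s_j-s+\frac2\tau=b^2+\frac2\tau\le\Big(b+\frac3\tau\Big)^2 .
\]
Thus $\|p-c\|\le b+3/\tau+\sqrt{1-s}=\beta+3/\tau$.
\end{proof}

\begin{exam}
Take $z=0$, $\beta=1.968$ and $\tau$ large. Then $\rho=2$. The filter keeps $p$ when no kept point is within about $0.968R$ of it and at most $k\tau$ kept points are within about $\sqrt2R$ of it. This rule already gives a factor below $2$.
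\end{exam}

\subsection{Unknown radius}

We run filters at a bounded number of scales and start new ones from a coarse summary, as in \cite{Gu,MK}. The coarse summary is a version of the doubling algorithm of \cite{CCFM} that allows outliers.

Call a subsequence $Q$ of $P$ a \emph{$\delta$-proxy} of $P$ if every point of $P\setminus Q$ has at least $z+1$ points of $Q$ within distance $\delta$.

\begin{lem}\label{lem:proxy}
Let $Q$ be a $\delta$-proxy of $P$. Then $f(P,C)\le f(Q,C)+\delta$ for every $C$. Every $\delta'$-proxy $Q'$ of $Q$ is a $(\delta+\delta')$-proxy of $P$.
\end{lem}
\begin{proof}
Let $p\in P\setminus Q$, and choose $z+1$ points of $Q$ within distance $\delta$ of $p$. One of them is within $f(Q,C)$ of $C$, which proves the first claim. Either all of them are in $Q'$, or one of them has $z+1$ points of $Q'$ within distance $\delta'$. This proves the second claim for $p$, and for points of $Q\setminus Q'$ it is immediate.
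\end{proof}

To \emph{thin} a sequence at distance $\delta$ is to scan it in order and keep a point if at most $z$ previously kept points are within distance $\delta$ of it. The result is a $\delta$-proxy of the sequence.

Put $g=k(z+1)+z$. The algorithm maintains a number $\ell\ge0$ and two subsequences $G$ and $W$. A radius $R$ is \emph{live} if it is an integer power of $1+1/\tau$ and $\ell\le R\le16\tau\ell$. For each live $R$ the algorithm runs Filter$(R)$, whose kept points form $T_R$. A filter that has kept $n^*+1$ points \emph{stops}: it retains them and ignores further input.

\begin{center}
\fbox{\parbox{0.88\textwidth}{
{\bf One-pass coreset algorithm}\\
Start with $\ell=0$ and $G=W=\emptyset$. For each arriving point $p$:
\begin{enumerate}
\item Pass $p$ to the filter of every live radius.
\item Append $p$ to $G$ if at most $z$ points of $G$ are within distance $4\ell$ of $p$.
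\item If $|G|=g+1$, do the following.
\begin{itemize}
\item[(i)] Set $W:=G$. Let $\Delta$ be the least number such that some point of $W$ has $z+1$ earlier points of $W$ within distance $\Delta$.
\item[(ii)] Set $\ell:=\Delta/2$, and let $G$ be $W$ thinned at distance $4\ell$.
\item[(iii)] Delete the filters whose radii are no longer live. For each newly live radius, start a filter and pass $W$ to it.
\end{itemize}
\end{enumerate}
The summary is $S=G\cup W\cup\bigcup_{R\text{ live}}T_R$.}}
\end{center}

\begin{lem}\label{lem:inv}
After each arrival, let $P$ be the sequence read so far. Then:
\begin{itemize}
\item[(a)] $|G|\le g$, and each point of $G$ has at most $z$ earlier points of $G$ within distance $4\ell$;
\item[(b)] $G$ is an $8\ell$-proxy of $P$;
\item[(c)] $f(W,C)\ge\ell$ for every $C$;
\item[(d)] for each live $R$, the sequence $Q_R$ passed to its filter is an $(R/\tau)$-proxy of $P$.
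\end{itemize}
\end{lem}
\begin{proof}
The statements hold initially. Steps 1 and 2 preserve them, except that $|G|$ may become $g+1$. Consider Step 3, and write $\ell$ and $\ell'=\Delta/2$ for the old and new values. The number $\Delta$ is well defined because $g+1\ge z+2$. By (a), $\Delta>4\ell$, so $\ell'>2\ell$.

Thinning at distance $4\ell'>\Delta$ removes at least one point, by the definition of $\Delta$. This restores (a). The sequence $W$ is an $8\ell$-proxy of $P$, and $8\ell+4\ell'\le8\ell'$, so Lemma \ref{lem:proxy} gives (b).

If $f(W,C)<\Delta/2$, then $k$ balls of radius less than $\Delta/2$ contain at least $g+1-z=k(z+1)+1$ points of $W$. One ball contains $z+2$ of them, and the last of these contradicts the minimality of $\Delta$. This proves (c).

A newly live radius satisfies $R\ge\ell'>\ell$ and was not live before, so $R>16\tau\ell$. Its input $W$ is an $8\ell$-proxy of $P$, and $8\ell<R/\tau$. This proves (d).
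\end{proof}

\begin{thm}\label{thm:upper}
At all times, $S$ is a $(\beta+4/\tau)(1+1/\tau)$-coreset of the points read so far. The algorithm stores
\[
O\big(\tau\log\tau\cdot(z+1)(k\tau)^{\rho(\beta)}\big)
\]
points, where the implied constant is absolute.
\end{thm}
\begin{proof}
There are $O(\tau\log\tau)$ live radii. Each filter holds at most $n^*+1$ points, and each of $G$ and $W$ holds at most $(k+1)(z+1)$. The size bound follows from (\ref{size}).

Fix $C$ and put $r=f(S,C)$. By Lemma \ref{lem:inv}(c), $r\ge\ell$. If $r\ge8\tau\ell$, then Lemmas \ref{lem:inv}(b) and \ref{lem:proxy} give
\[
f(P,C)\le f(G,C)+8\ell\le(1+1/\tau)r .
\]

Otherwise $0<\ell\le r<8\tau\ell$. Let $R$ be the power of $1+1/\tau$ with $r\le R<(1+1/\tau)r$. This radius is live, and $f(T_R,C)\le r\le R$. By Lemma \ref{lem:sparse}, $|T_R|\le n^*$, so the filter has not stopped. Every point of $Q_R$ was therefore either kept or rejected by its rule, and Lemma \ref{lem:cover} gives $f(Q_R,C)\le(\beta+3/\tau)R$. By Lemmas \ref{lem:inv}(d) and \ref{lem:proxy},
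\[
f(P,C)\le(\beta+4/\tau)R\le(\beta+4/\tau)(1+1/\tau)\,r. \qedhere
\]
\end{proof}

\subsection{Approximation algorithm for (KC)}

\begin{cor}\label{cor:stream}
For every $\alpha>\sqrt2$, a deterministic one-pass algorithm maintains an $\alpha$-coreset with $O_\alpha((z+1)k^{\rho(\alpha)})$ stored points. From these points one can compute centers $C^*$ and a number $V$ with
\[
v({\rm KC})\le f(P,C^*)\le V\le\alpha\, v({\rm KC}).
\]
For $\alpha=\sqrt2+\eps$ with $0<\eps\le1$, at most $(z+1)(2k/\eps)^{O(1/\sqrt\eps)}$ points suffice, with an absolute constant in the exponent.
\end{cor}
\begin{proof}
By Proposition \ref{prop:rho}(b), there is a $\beta\in(\sqrt2,\alpha)$ with $\rho(\beta)=\rho(\alpha)$. Choose $\tau$ so large that $(\beta+4/\tau)(1+1/\tau)\le\alpha$, and apply Theorem \ref{thm:upper}. Let $C^*$ minimize $f(S,\cdot)$, and put $V=\alpha f(S,C^*)$. Then $f(P,C^*)\le V$ by (\ref{core}), and $f(S,C^*)\le v({\rm KC})$ because $S$ is a subsequence of $P$.

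For the last assertion take $\beta=\sqrt2+\eps/2$ and $\tau=\lceil16/\eps\rceil$. Then $(\beta+4/\tau)(1+1/\tau)\le\beta+7/\tau\le\alpha$, and $\rho(\beta)=O(1/\sqrt\eps)$ by Proposition \ref{prop:rho}.
\end{proof}

\begin{rem}
The algorithm needs no knowledge of the length or the spread of the stream. Each arrival costs $O_\alpha((z+1)k^{\rho(\alpha)}+(z+1)^2k^2)$ distance evaluations. Only the final computation of $C^*$ takes exponential time. It can be done in polynomial space by trying every assignment of $S$ to $k$ clusters and at most $z$ outliers, and solving a smallest-ball problem for each cluster. For $\alpha<1.822$, a polynomial running time would imply ${\rm P}={\rm NP}$ \cite{FG}. For $k=1$ and $z=0$, the dependence on $\eps$ in \cite{AS,HMV} is much better than ours.
\end{rem}

\section{Lower bounds}

\subsection{A tree of simplices}

We now build a point set on which Lemmas \ref{lem:pack} and \ref{lem:lens} are nearly tight at every level.

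\begin{lem}\label{lem:tree}
Let $\alpha>\sqrt2$, $\rho=\rho(\alpha)$, $k\ge\rho$ and $m=\lfloor k/\rho\rfloor+1$. There is a set $L$ of $m^\rho$ points in a Euclidean space with the following property. For each $p\in L$ there is a set $C_p$ of at most $k$ centers such that
\begin{equation}\label{isolate}
\dist(p,C_p)>\alpha,\qquad \dist(q,C_p)\le1\quad\text{for all }q\in L\setminus\{p\}.
\end{equation}
If $\alpha$ is not one of the breakpoints $\alpha_j$, the dimension can be taken to be $O_\alpha(\log(k+1))$.
\end{lem}
\begin{proof}
Let $s_0<\cdots<s_\rho$ be given by (\ref{rec}). Take the complete $m$-ary tree of height $\rho$, with the leaves at height $0$. Assign mutually orthogonal subspaces $E_u$ of dimension $m-1$ to the internal nodes $u$. To the children $v$ of $u$ assign unit vectors $w_v\in E_u$ that form a regular simplex, so that $\|w_v-w_{v'}\|^2=2m/(m-1)$ for $v\ne v'$.

Place the root at the origin. Place a node $v$ of height $j$ with parent $u$ at
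\[
o_v=o_u+\sqrt{s_{j+1}-s_j}\;w_v .
\]
Let $L$ consist of the positions of the leaves, and identify each leaf with its position. If $q$ is a leaf of the subtree rooted at a node $v$ of height $j$, then $\|q-o_v\|^2=s_j$. Moreover, $q-o_v$ lies in the sum of the spaces $E_u$ with $u$ in that subtree.

Fix a leaf $p$. Let $U_p$ be the set of nodes that are not on the path from the root to $p$ but whose parents are. Then $|U_p|=\rho(m-1)\le k$, and every other leaf belongs to the subtree of some $v\in U_p$. Let $v\in U_p$ have height $j\le\rho-1$, and let $v'$ be its sibling on the path. We have
\[
p-o_v=(p-o_{v'})+\sqrt{s_{j+1}-s_j}\,(w_{v'}-w_v).
\]
The two terms are orthogonal to each other, and to $q-o_v$ for every leaf $q$ of the subtree of $v$. By (\ref{id1}),
\begin{equation}\label{far}
\|p-o_v\|^2=s_j+\frac{2m}{m-1}(s_{j+1}-s_j)>2s_{j+1}-s_j=\big(\alpha-\sqrt{1-s_j}\big)^2 .
\end{equation}
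Define
\[
c_v=o_v+\sqrt{1-s_j}\;\frac{o_v-p}{\|o_v-p\|}.
\]
By orthogonality, $\|q-c_v\|^2=s_j+(1-s_j)=1$ for every leaf $q$ of the subtree of $v$. By (\ref{far}), $\|p-c_v\|=\|p-o_v\|+\sqrt{1-s_j}>\alpha$. So $C_p=\{c_v:v\in U_p\}$ satisfies (\ref{isolate}), which also shows that distinct leaves have distinct positions.

If $\alpha$ is not a breakpoint, choose $\alpha'>\alpha$ with $\rho(\alpha')=\rho$ and carry out the construction for $\alpha'$. It involves at most $(k+1)m^\rho$ leaves and centers. The Johnson--Lindenstrauss lemma \cite{JL} states that, for fixed $\kappa\in(0,1)$, any $n$ points can be mapped into dimension $O_\kappa(\log n)$ with all distances multiplied by factors in $[\kappa,1]$. With $\kappa=\alpha/\alpha'$, the images satisfy (\ref{isolate}).
\end{proof}

\begin{thm}\label{thm:main}
Let $k\ge1$ and $z\ge0$. If $\alpha>\sqrt2$ and $\rho=\rho(\alpha)$, then
\[
(z+1)\big(\lfloor k/\rho\rfloor+1\big)^{\rho}\le N(k,z,\alpha)\le O_\alpha\big((z+1)k^{\rho}\big).
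\]
Hence $N(k,z,\alpha)=\Theta_\alpha((z+1)k^{\rho(\alpha)})$. If $1\le\alpha\le\sqrt2$, then $N(k,z,\alpha)=\infty$.
\end{thm}
\begin{proof}
The upper bound is Corollary \ref{cor:stream}. If $k<\rho$, the lower bound is $z+1$, and it is witnessed by $z+1$ copies of one point. For $k\ge\rho$, let $P$ contain $z+1$ copies of each point of $L$. If $S$ omits a copy of $p$, then $f(S,C_p)\le1$ and $f(P,C_p)>\alpha$ by (\ref{isolate}). So $P$ is its only $\alpha$-coreset.

The case $\alpha\le\sqrt2$ is essentially the observation of \cite{AS} for $k=1$. Take $z+1$ copies of each vertex of a regular simplex with arbitrarily many vertices, centered at the origin and of circumradius $1/\sqrt2$. For a vertex $p$, the center $-p$ is at distance $\sqrt2$ from $p$ and at distance less than $1$ from every other vertex. Again no point can be omitted.
\end{proof}

\subsection{Arbitrary summaries}

The exponent does not improve if the summary is allowed to be something other than a subsequence. We use the standard lower bound for the index problem; see \cite{KNR}.

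\begin{lem}\label{lem:index}
Suppose that every $X\in\{0,1\}^n$ is encoded by a random message of $b$ bits, from which any specified coordinate of $X$ can be recovered with probability at least $2/3$. The encoder and decoder may share randomness independent of $X$. Then $b\ge0.08n$.
\end{lem}
\begin{proof}
Let $X$ be uniform, let $Y$ be the message, and let $Z$ be the shared randomness. Independence of the coordinates and Fano's inequality give
\[
b\ge I(X;Y\mid Z)\ge\sum_{i=1}^nI(X_i;Y\mid Z)\ge(1-H(1/3))\,n\ge0.08n,
\]
where $H$ is the binary entropy function.
\end{proof}

\begin{thm}\label{thm:bits}
Let $\alpha>\sqrt2$ and $k\ge\rho=\rho(\alpha)$. Suppose that a randomized $b$-bit summary of $P$ yields, for each fixed $C$ and with probability at least $2/3$, a number between $f(P,C)/\alpha$ and $f(P,C)$. Then, in the dimension provided by Lemma \ref{lem:tree},
\[
b\ge0.08\,(k/\rho)^{\rho}.
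\]
\end{thm}
\begin{proof}
For $X\subseteq L$, let $P_X$ contain $z+1$ copies of each point of $X$. By (\ref{isolate}), a correct answer to the query $C_p$ exceeds $1$ if $p\in X$, and is at most $1$ otherwise. Apply Lemma \ref{lem:index} with $n=|L|\ge(k/\rho)^\rho$.
\end{proof}

Thus, away from the breakpoints, the bounds of Corollary \ref{cor:stream} and Theorem \ref{thm:bits} have the same exponent of $k$ already in dimension $O_\alpha(\log(k+1))$.

\subsection{Estimating the optimal value}

An algorithm for (KC) alone need not answer queries about arbitrary centers. Even so, its space cannot be linear in $k$ throughout the range of Corollary \ref{cor:stream}.

\begin{thm}\label{thm:value}
Let $z=0$, $k\ge2$, $d\ge k+3$ and $\alpha<1+1/\sqrt2$. Suppose that a randomized one-pass algorithm returns, with probability at least $2/3$, a number $V$ with $v({\rm KC})\le V\le\alpha\,v({\rm KC})$. Then it uses at least $k^2/50$ bits.
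\end{thm}
\begin{proof}
Let $m=\lfloor k/2\rfloor+1$, and let $e_1,\ldots,e_m,e'_0,\ldots,e'_m$ be orthonormal. Put $q_{ab}=3e'_a+e_b$ for $1\le a,b\le m$. The stream begins with the points $q_{ab}$ indexed by a set $X\subseteq\{1,\ldots,m\}^2$. To decide from the memory state whether a given pair $(a,b)$ is in $X$, append the points
\[
y_j=q_{ab}+(1+\sqrt2)(e_j-e_b)\quad(j\ne b),\qquad\qquad 3e'_i\quad(1\le i\le m,\ i\ne a),
\]
and also $3e'_0$ if $k$ is odd. Exactly $k$ points are appended.

Suppose that $(a,b)\notin X$. Use the appended points $3e'_i$ as centers; they cover all $q_{ij}$ with $i\ne a$ within distance $1$. For each $j\ne b$, use the midpoint of $q_{aj}$ and $y_j$, which are at distance $2$. This gives $k$ centers and shows that $v({\rm KC})\le1$.

Suppose that $(a,b)\in X$. Then $q_{ab}$ and the appended points are $k+1$ points at pairwise distance at least $2+\sqrt2$. So $v({\rm KC})\ge1+1/\sqrt2$.

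A correct $V$ distinguishes the two cases. By Lemma \ref{lem:index}, the memory state has at least $0.08m^2\ge k^2/50$ bits.
\end{proof}

\section{Conclusion}

Two elementary facts about balls determine the size of dimension-free coresets for Euclidean $k$-center. For every $\alpha>\sqrt2$ the size is $\Theta_\alpha(k^{\rho(\alpha)})$, and a deterministic one-pass algorithm attains it. In particular, the streaming ratio drops below $2$ with $O(k^2)$ stored points, and it approaches $\sqrt2$ in polynomial space, with or without outliers.

The matching lower bounds concern summaries that serve all sets of centers. For algorithms that only have to solve (KC), we have not shown that the exponent $\rho(\alpha)$ or the limit $\sqrt2$ is optimal. It remains open whether such an algorithm can beat the ratio $2$ with $o(k^2)$ stored points, and what the best ratio in polynomial space is. Also, the factor $z+1$ has been shown to be necessary only for unweighted coresets.

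\end{document}
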